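\documentclass[10pt,oneside,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\db{\overline\partial}
\newcommand\Hs{{\mathcal H}^2}
\newcommand\tr{\operatorname{tr}}
\newcommand\vol{\operatorname{vol}}
\newcommand\supp{\operatorname{supp}}

\begin{document}
\title[Currents and cycles on strong KT manifolds]{Regularization of currents and compactness of cycles on strong K\"ahler with torsion manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend two basic tools of K\"ahler geometry to strong K\"ahler with torsion (strong KT) manifolds. The first is Demailly's regularization: on any compact complex manifold, a positive $\partial\db$-closed $(1,1)$-current can be smoothed in its Aeppli class with a loss of positivity controlled by its Lelong numbers. This gives a sharp extension theorem for strong KT metrics and shows that they descend under finite maps. The second is the Fujiki--Lieberman theorem: on a compact strong KT manifold, every irreducible component of the cycle space containing one K\"ahler submanifold is compact, and all its cycles are in Fujiki's class $\mathcal C$. We give applications to fibrations and foliations.
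\end{abstract}
\maketitle

\section{Introduction}
Let $(M,J,g)$ be a Hermitian manifold of complex dimension $n$, with fundamental form $F$. The metric is {\em strong KT}, or {\em pluriclosed}, if $\partial\db F=0$, that is, if the torsion $3$-form of its Bismut connection is closed. All compact complex surfaces carry such metrics \cite{Ga}, and there are non-K\"ahler examples in every higher dimension.

Fino and Tomassini \cite{FT} asked how much of K\"ahler geometry survives under this condition. They showed that it is unstable under deformations but is preserved by blow-ups, and they studied extension across a point and resolutions of orbifolds.

The bimeromorphic geometry of K\"ahler manifolds rests on two deeper results: the regularization of closed positive currents \cite{De} and the compactness of the components of the cycle space \cite{Fu,Li}. Their proofs use $dF=0$ in an essential way, through local plurisubharmonic potentials in the first case and through the homological nature of volume in the second. Neither is available for a strong KT metric. We prove that both results nevertheless have strong KT versions.

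In Section \ref{regularization} we prove the following. Here $\|T\|$ is the mass measure of a current $T$.

\smallskip
\noindent{\bf Theorem \ref{reg}.} {\em Let $M$ be a compact complex manifold with a Hermitian form $F_0$. There is a constant $A$ with the following property. If $T$ is a real pluriclosed $(1,1)$-current and $T\geq\gamma$ for a continuous form $\gamma$, then the Aeppli class of $T$ contains smooth forms $T_\epsilon$ such that}
$$
T_\epsilon\geq\gamma-\big(A\,\epsilon^{2-2n}\|T\|(B(x,A\epsilon))+o(1)\big)F_0\qquad(\epsilon\to0).
$$

For closed currents this is due to Demailly \cite{De}. For pluriclosed currents on K\"ahler manifolds, Dinh and Sibony \cite{DS} obtained approximations by differences of positive forms, which do not retain a lower bound.

It follows that $M$ is strong KT as soon as it carries a strictly positive pluriclosed current without Lelong numbers. In Section \ref{extension} we deduce two consequences. Strong KT metrics descend under finite maps, as K\"ahler metrics do by a theorem of Varouchas \cite{Va}. Moreover, for $n\geq3$, the point in the extension theorem of \cite{FT} can be replaced by any closed set of zero $2$-dimensional Hausdorff measure. It cannot be replaced by a curve.

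Section \ref{cycles} contains the compactness theorem. Recall that a compact complex space is in Fujiki's class $\mathcal C$ if it is a holomorphic image of a compact K\"ahler manifold.

\smallskip
\noindent{\bf Theorem \ref{compact}.} {\em Let $M$ be a compact strong KT manifold and let $\Gamma$ be an irreducible component of its cycle space. If $\Gamma$ contains one connected submanifold admitting a K\"ahler metric, then $\Gamma$ is compact. Every irreducible component of every cycle in $\Gamma$ is in class $\mathcal C$, and is K\"ahler if it is smooth.}

\smallskip
For curves, compactness is due to Ivashkovich \cite{Iv}; see also Verbitsky \cite{Ve}. It holds because area is pluriharmonic on the cycle space. For cycles of dimension $k\geq2$ this argument fails, since $F^k$ need not be pluriclosed. We use instead a cohomological volume, of the kind studied by Dinew and Popovici \cite{DiP} for Hermitian-symplectic metrics, and show that its logarithm is plurisuperharmonic. Limits of K\"ahler manifolds in smooth families are also the subject of the recent paper \cite{LS}, which we do not use.

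In Section \ref{fibrations} we show that a fibration of a compact strong KT manifold with one smooth K\"ahler fibre is automatically polarized. For submersions we obtain an analogue of the theorems of Blanchard \cite{Bl} and Varouchas.

\smallskip
\noindent{\bf Theorem \ref{subm}.} {\em Let $f:M\to N$ be a holomorphic submersion of compact manifolds with connected fibres, one of which is K\"ahler with $b_1=0$. Then $M$ is strong KT if and only if $N$ is strong KT and $M$ carries a closed real $(1,1)$-form which is positive on the fibres. In particular, if $M$ is strong KT and $N$ is K\"ahler, then $M$ is K\"ahler.}

\smallskip
We also extend the global stability theorem for holomorphic foliations. The examples of Section \ref{examples} show that the main hypotheses are necessary.

Two natural statements are not proved here. We do not know whether a strictly positive pluriclosed current with arbitrary Lelong numbers forces $M$ to have a strong KT modification, as happens in the K\"ahler case \cite{DP}. We also do not treat singular fibres in Theorem \ref{subm}.

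\section{Regularization of pluriclosed currents}\label{regularization}
All manifolds are connected. We write $d^c=i(\db-\partial)$ and, for a real $1$-form or $1$-current $S$,
$$
DS=(dS)^{1,1}.
$$
A real $(1,1)$-current $T$ is {\em pluriclosed} if $dd^cT=0$, and its {\em Aeppli class} consists of the currents $T+DS$. Aeppli cohomology can be computed with either forms or currents. Thus two smooth forms in the same class differ by $DS$ with $S$ smooth.

\begin{lemma}\label{local}
On a ball in $\C^n$, every real pluriclosed $(1,1)$-current $T$ is of the form $DS$.
\end{lemma}
\begin{proof}
Since $\partial T$ is $\db$-closed, $\partial T=-\db b$ for a $(2,0)$-current $b$. Then $\partial b$ is a closed holomorphic $3$-form. After adding a holomorphic $2$-form to $b$, we may assume $\partial b=0$. The current $T+b+\overline b$ is then closed, hence exact.
\end{proof}

A convolution of variable radius does not preserve pluriclosedness, but an explicit correction term repairs this. The construction is modelled on de Rham's smoothing operators and on Kiselman's treatment of the radius as a complex variable \cite{Ki}.

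Fix a smooth probability density $\rho(z)=\chi(|z|^2)$ supported in the unit ball of $\C^n$. Put $\sigma(z)=\frac12\int_{|z|^2}^\infty\chi$, so that $\sigma$ is smooth, is supported in the unit ball, and satisfies $\nabla\sigma=-\rho z$. For a $2$-form $T$ put $\tr T=\sum_jT(\partial_{x_j},\partial_{y_j})$. This depends only on $T^{1,1}$.

Let $U\subset\C^n$ be a ball and let $\eta\in C^\infty_c(U)$ with $0\leq\eta\leq1$. For small $\epsilon>0$ and $|z|\leq1$, set
$$
\varphi_z(x)=x+\epsilon\eta(x)z,\qquad L_zv=v+2\epsilon\,\partial\eta(v)\,z .
$$
The map $\varphi_z$ is a diffeomorphism of $U$, and $L_z:T_xU\to T_{\varphi_z(x)}U$ is complex linear. Define $R=P+\epsilon^2Q$ on real $(1,1)$-forms by
\begin{align*}
(PT)_x(v,v')&=\int T_{\varphi_z(x)}(L_zv,L_zv')\,\rho(z)\,dz,\\
(QT)_x&=\Big(\int(\tr T)(\varphi_z(x))\,\sigma(z)\,dz\Big)\,(\eta\,dd^c\eta-d\eta\wedge d^c\eta)_x .
\end{align*}
These operators extend continuously to currents. The operator $P$ preserves positivity, and $RT=T$ outside $\supp\eta$.

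\begin{prop}\label{operator}
For every real $1$-current $S$ on $U$ there is a real $1$-current $S'$, equal to $S$ outside $\supp\eta$, such that $R(DS)=DS'$.
\end{prop}
\begin{proof}
Put
$$
\mu(x)=\int(\tr dS)(\varphi_z(x))\,\sigma(z)\,dz,\qquad
S'=\int\varphi_z^*S\,\rho(z)\,dz+\epsilon^2\mu\,\eta\,d^c\eta .
$$
By density we may assume that $S$ is smooth. The identity is clear in the interior of $\{\eta=0\}$, so by continuity it suffices to prove it on $\{\eta>0\}$.

Consider the holomorphic maps $\Phi_z(x,w)=x+wz$, for small $w\in\C$, and the $1$-form $\mathcal S=\int\Phi_z^*S\,\rho(z)\,dz$. It is invariant under rotations of $w$, because $\rho$ is radial. Let $\xi$ generate these rotations and put $m=\mathcal S(\xi)$. Cartan's formula gives $\iota_\xi d\mathcal S=-dm$. For $r>0$, integration by parts gives
$$
m(x,r)=r\int S_{x+rz}(iz)\,\rho(z)\,dz=r^2\int(\tr dS)(x+rz)\,\sigma(z)\,dz .
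$$

Let $s(x)=(x,\epsilon\eta(x))$ and $\beta=d^c\log\eta$. Writing $m$ also for $m\circ s$, we have $m=\epsilon^2\eta^2\mu$ and $S'=s^*\mathcal S+m\beta$. Lift a tangent vector $v$ to
$$
\tilde v=s_*v+\beta(v)\xi=(v,\,2\epsilon\,\partial\eta(v)).
$$
Then $d\Phi_z(\tilde v)=L_zv$, and $\iota_\xi d\mathcal S=-dm$ yields
$$
d\mathcal S(\tilde v,\tilde v')=(s^*d\mathcal S+dm\wedge\beta)(v,v').
$$
Therefore
$$
dS'(v,v')=\int (dS)_{\varphi_z(x)}(L_zv,L_zv')\,\rho(z)\,dz+m\,dd^c\log\eta\,(v,v').
$$
Now take $(1,1)$-parts. The first term gives $P(DS)$, because $L_z$ is complex linear. The second term is $\epsilon^2Q(DS)$.
\end{proof}

\begin{theorem}\label{reg}
Let $M$ be a compact complex manifold of dimension $n$ with a Hermitian form $F_0$. There is a constant $A$ with the following property. Let $T$ be a real pluriclosed $(1,1)$-current with $T\geq\gamma$, where $\gamma$ is a continuous real $(1,1)$-form. Then, for small $\epsilon>0$, the Aeppli class of $T$ contains a smooth form $T_\epsilon$ such that
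\begin{equation}\label{loss}
T_\epsilon\geq\gamma-(A\lambda_\epsilon+\delta_\epsilon)F_0,\qquad
\lambda_\epsilon(x)=\epsilon^{2-2n}\|T\|(B(x,A\epsilon)),
\end{equation}
where the constants $\delta_\epsilon$ tend to $0$ with $\epsilon$.
\end{theorem}
\begin{proof}
Choose coordinate balls $U_1,\dots,U_l$ and functions $\eta_j\in C_c^\infty(U_j)$ as above, such that the interiors of the sets $\{\eta_j=1\}$ cover $M$. Extend the corresponding diffeomorphisms $\varphi_{j,z}$ and operators $R_j=P_j+\epsilon^2Q_j$ by the identity outside $U_j$. By Lemma \ref{local} and Proposition \ref{operator}, each $R_j$ maps a pluriclosed current to a current in the same Aeppli class. Set
$$
T_\epsilon=R_1\cdots R_lT=P_1\cdots P_lT+\epsilon^2ET .
$$
Both $P_1\cdots P_l$ and $E$ are operators of the form
$$
T\longmapsto\int \kappa(x,z)\,T_{\psi(x,z)}\,dz_1\cdots dz_l,\qquad
\psi(x,z)=\varphi_{l,z_l}\circ\cdots\circ\varphi_{1,z_1}(x).
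$$
Here the linear maps $\kappa(x,z)$ are smooth in $(x,z)$, are supported in $\{|z_j|\leq1\}$, and are bounded independently of $\epsilon$.

Each point of $M$ is the centre of a ball, of radius independent of the point, on which some $\eta_j$ equals $1$. For $x$ near that point and the other variables fixed, the map $z_j\mapsto\psi(x,z)$ is an affine map with linear part $\epsilon\,\mathrm{Id}$, followed by diffeomorphisms $C^1$-close to the identity. We may thus use $y=\psi(x,z)$ as integration variable in place of $z_j$. It follows that both operators have smooth kernels, bounded by $C\epsilon^{-2n}$ and supported in $\{d(x,y)<C\epsilon\}$. Hence $T_\epsilon$ is smooth and
$$
|\epsilon^2ET|(x)\leq C\epsilon^{2-2n}\|T\|(B(x,C\epsilon)).
$$
Finally $P_1\cdots P_lT\geq P_1\cdots P_l\gamma$, and the right-hand side converges uniformly to $\gamma$.
\end{proof}

\section{Extension and descent of strong KT metrics}\label{extension}
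Let $T$ be a positive pluriclosed $(1,1)$-current. By \cite{Sk}, in local coordinates the ratio
$$
r^{2-2n}\int_{B(x,r)}T\wedge(dd^c|z|^2)^{n-1}
$$
is nondecreasing in $r$. Up to a constant, its limit as $r\to0$ is the Lelong number $\nu(T,x)$. So the functions $\lambda_\epsilon$ in \eqref{loss} are uniformly bounded, and they tend to $0$ at every point where $\nu(T,x)=0$. We denote the $2$-dimensional Hausdorff measure by $\Hs$.

\begin{theorem}\label{criterion}
Let $T$ be a pluriclosed $(1,1)$-current on a compact complex manifold $M$, with $T\geq\gamma$ for a continuous form $\gamma\geq0$. Suppose that, outside a set $K$ with $\Hs(K)=0$, the form $\gamma$ is positive definite and $\nu(T,\cdot)$ vanishes. Then the Aeppli class of $T$ contains the fundamental form of a strong KT metric.
\end{theorem}
\begin{proof}
We use duality as in \cite{HL}. Suppose that the affine space of smooth forms in the class does not meet the open cone of positive definite forms. By the Hahn--Banach theorem there is a positive current $\Theta\neq0$ of bi-dimension $(1,1)$ which is nonpositive on this affine space. It vanishes on all forms $DS$, so it is closed.

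Lelong's monotonicity formula gives $\|\Theta\|(B(x,r))\leq Cr^2$, and hence $\|\Theta\|(K)=0$. By \eqref{loss},
$$
0\geq\Theta(T_\epsilon)\geq\Theta(\gamma)-\int_M(A\lambda_\epsilon+\delta_\epsilon)\,\Theta\wedge F_0 .
$$
The integral tends to $0$ by dominated convergence, while $\Theta(\gamma)>0$. This is a contradiction.
\end{proof}

\begin{theorem}\label{ext}
Let $M$ be a compact complex manifold of dimension $n\geq3$ and let $K\subset M$ be a closed set with $\Hs(K)=0$. If $M\setminus K$ has a strong KT metric, then so does $M$.
\end{theorem}
\begin{proof}
Let $F$ be the fundamental form on $M\setminus K$. We first show that $F$ is locally integrable on $M$ and defines a pluriclosed current $T$. Extension theorems of this kind are proved in \cite{AB,DEE}; we include the short argument needed here.

Take coordinates centred at a point of $K$. The image of $K\setminus\{0\}$ in $\C\mathbb P^{n-1}$ is $\Hs$-null. The complex $2$-planes containing a given line have complex codimension $n-2\geq1$ in the Grassmannian. So almost every $2$-plane $\Pi$ through $0$ meets $K$ only at $0$.

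Fix such a plane and write $z=(z',t)\in\Pi\oplus\Pi^\perp$. Choose $r>0$ and a ball $B'\subset\Pi^\perp$ about $0$ such that $K$ misses $\{r/2\leq|z'|\leq r\}\times\overline{B'}$. The projection of $K$ to $\Pi^\perp$ has measure zero. Thus for almost every $t\in B'$ the slice $\Sigma_t=\{|z'|\leq r\}\times\{t\}$ misses $K$, and Stokes' theorem gives
\begin{equation}\label{slice}
\int_{\Sigma_t}F\wedge dd^c\phi=0\qquad\text{for all }\phi\in C_c^\infty(\{|z'|<r\}).
\end{equation}

Take $\phi$ equal to $|z'|^2$ for $|z'|\leq r/2$. Then \eqref{slice} bounds the mass of $F|_{\Sigma_t}$ uniformly in $t$. Hence the trace of $F$ along $\Pi$ is integrable near $0$. Using finitely many planes, we see that $F$ is integrable near $0$. Let $v_\Pi$ be the pull-back of the volume form of $\Pi^\perp$. By \eqref{slice} and Fubini's theorem, $dd^cT\wedge v_\Pi=0$ near $0$. Finitely many of the $v_\Pi$ span the constant $(n-2,n-2)$-forms, so $dd^cT=0$.

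The Lelong numbers of $T$ vanish outside $K$. Choose a continuous function $0\leq\theta\leq1$ vanishing exactly on $K$, small enough for $\gamma=\theta F$ to extend continuously by zero. Theorem \ref{criterion} now applies.
\end{proof}

\begin{theorem}\label{finite}
Let $f:M\to N$ be a surjective holomorphic map of compact complex manifolds, whose fibres are finite outside a finite subset of $N$. If $M$ is strong KT, then so is $N$.
\end{theorem}
\begin{proof}
The current $T=f_*F$ is pluriclosed. We have $F\geq c\,f^*F_N$ for a Hermitian form $F_N$ on $N$ and some $c>0$, so $T\geq cF_N$.

Let $y\in N$ have a finite fibre. The preimage of a small ball about $y$ is a disjoint union of relatively compact open subsets of coordinate charts. On it $F\leq dd^c\psi$ for a smooth plurisubharmonic function $\psi$. Then $T\leq dd^c(f_*\psi)$ near $y$, and $f_*\psi$ is a continuous plurisubharmonic function. Hence $\nu(T,y)=0$, and Theorem \ref{criterion} applies.
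\end{proof}

\section{K\"ahler submanifolds of strong KT manifolds}\label{cycles}
We use the following results on a compact complex manifold $Z$ of dimension $k$.
\begin{enumerate}
\item[(a)] If $Z$ is K\"ahler, its K\"ahler cone is a connected component of the set of real $(1,1)$-classes $\alpha$ with $\int_Y\alpha^{\dim Y}>0$ for all irreducible subvarieties $Y$ \cite{DP}.
\item[(b)] Let $\theta$ be a smooth real $(1,1)$-form with $\int_Z\theta\wedge G\geq0$ for all positive definite $dd^c$-closed $(k-1,k-1)$-forms $G$. Then $\theta+dd^c\psi\geq0$ for some distribution $\psi$ \cite{La}.
\item[(c)] If $Z$ carries a closed $(1,1)$-current dominating a Hermitian form, then $Z$ is in class $\mathcal C$ \cite{DP}. If $Z$ is in class $\mathcal C$ and is strong KT, then it is K\"ahler \cite{Ch}.
\end{enumerate}

Suppose that $Z$ is K\"ahler and that $F$ is the fundamental form of a strong KT metric on $Z$. By the $\partial\db$-lemma, $\partial F=\partial\db s$ for a $(1,0)$-form $s$. With $S=s+\overline s$, the form $a=F-DS$ is closed. Its class $\alpha\in H^{1,1}(Z,\R)$ does not depend on $s$, again by the $\partial\db$-lemma. We set
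$$
V(Z)=\int_Z\alpha^k .
$$
The class $\alpha$ is also represented by $\tau=a+dS=F+b+\overline b$, where $b=\partial s$. We have
\begin{equation}\label{powers}
(\tau^p)^{p,p}=\sum_{j\geq0}\frac{p!}{(j!)^2(p-2j)!}\,F^{p-2j}\wedge b^j\wedge\overline b{}^j\ \geq\ F^p,
\end{equation}
in the sense that the difference is nonnegative on every complex $p$-plane.

\begin{lemma}\label{class}
The class $\alpha$ is K\"ahler and $V(Z)\geq\int_ZF^k$. Moreover $\alpha$ contains a closed current $\Theta\geq F/k$ with $\int_Z\Theta\wedge F^{k-1}\leq V(Z)$.
\end{lemma}
\begin{proof}
Let $\omega$ be a K\"ahler form. Applying \eqref{powers} to $F+t\omega$, we see that $\alpha+t[\omega]$ satisfies the inequalities in (a) for all $t\geq0$. It is K\"ahler for large $t$, so $\alpha$ is K\"ahler. The inequality for $V=V(Z)$ is the case $p=k$ of \eqref{powers}.

For the last assertion we use an argument of Chiose \cite{Ch} and Popovici \cite{Po}. Let $G$ be as in (b). By Yau's theorem there is a K\"ahler form $\chi\in\alpha$ with $\chi^k=c\,F\wedge G$, where $c=V/\int F\wedge G$. Diagonalizing $F$ with respect to $\chi$ gives the pointwise inequality
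$$
(\chi\wedge G)\,(\chi^{k-1}\wedge F)\geq\tfrac1k\,\chi^k\,(F\wedge G)=\tfrac ck\,(F\wedge G)^2 .
$$
Now $\int\chi\wedge G=\int a\wedge G$ and $\int\chi^{k-1}\wedge F=V$. The Cauchy--Schwarz inequality therefore yields $\int a\wedge G\geq\frac1k\int F\wedge G$. By (b) there is a current $\Theta=a+dd^c\psi\geq F/k$. Finally, \eqref{powers} gives $\int\Theta\wedge F^{k-1}\leq\int\Theta\wedge\tau^{k-1}=V$.
\end{proof}

For a compact K\"ahler submanifold $Z$ of a strong KT manifold $(M,F)$, we define $\alpha$ and $V(Z)$ using $F|_Z$.

\begin{lemma}\label{limit}
Let $Z_j$ be compact K\"ahler submanifolds of a strong KT manifold $M$, converging as cycles to a compact cycle $Z$. If $V(Z_j)$ is bounded, then every smooth irreducible component $Z'$ of $Z$ is K\"ahler.
\end{lemma}
\begin{proof}
Regard the currents $\Theta_j$ of Lemma \ref{class} as closed positive currents on $M$, of bi-dimension $(k-1,k-1)$. Their masses are bounded, so a subsequence converges. The limit $\Theta$ is closed and positive, is supported on $Z$, and satisfies $\Theta\geq\frac1kF\wedge[Z]$.

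Away from the other components of $Z$, the support theorem identifies $\Theta$ with a closed positive $(1,1)$-current on $Z'$, of finite mass. By the Skoda--El Mir theorem its trivial extension to $Z'$ is closed; for both theorems see \cite[Chapter III]{De2}. This extension dominates $F/k$, so $Z'$ is K\"ahler by (c).
\end{proof}

Let $p:W\to B$ be a proper holomorphic submersion with connected fibres $Z_y$ of dimension $k\geq1$. Let $W\to M$ be a holomorphic map which embeds each fibre in the strong KT manifold $M$. We write $F$ also for its pull-back to $W$. The set $B_K$ of points with K\"ahler fibre is open \cite{KS}. Define
$$
u(y)=-\log V(Z_y)\quad\text{for }y\in B_K,\qquad u(y)=-\infty\quad\text{otherwise}.
$$

\begin{prop}\label{psh}
If $B_K\neq\emptyset$, then $u$ is plurisubharmonic on $B$. If $u$ is constant, then the classes $\alpha(y)$ form a flat section of $R^2p_*\R$.
\end{prop}
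\begin{proof}
We first work over $B_K$. Locally on the base there is a smooth family of K\"ahler metrics, and its Green operators depend smoothly on $y$ \cite{KS}. So the forms $s$ above can be chosen smoothly in $y$. A partition of unity on the base gives a real $1$-form $S$ on $p^{-1}(B_K)$ such that
$$
F'=F-DS
$$
is closed on each fibre. The $(2,1)$-form $\partial F'$ is then $d$-closed and vanishes on the fibres.

Restrict to a disc in $B_K$ with coordinate $z$, and let $v$ be a $(1,0)$-lift of $\partial_z$. Put
$$
\theta=(\iota_v\partial F')|_{Z_z},\qquad \zeta=(\iota_{\overline v}\partial F')|_{Z_z}.
$$
These forms have types $(1,1)$ and $(2,0)$, and they do not depend on the lift. They are closed: by Cartan's formula their differentials are derivatives of the restriction of $\partial F'$ to the fibres, which is zero. The Gauss--Manin derivative of $\alpha$ is
\begin{equation}\label{GM}
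\nabla_{\partial_z}\alpha=[\iota_vdF']=[\theta+\overline\zeta].
\end{equation}

We have $V=p_*(F'^k)$ and
$$
\partial\db(F'^k)=k(k-1)\,\partial F'\wedge\db F'\wedge F'^{k-2}.
$$
In a smooth splitting of $TW$ we may write $\partial F'=dz\wedge\theta+d\overline z\wedge\zeta$, modulo multiples of $dz\wedge d\overline z$. Hence
$$
V_z=k\int_{Z_z}\theta\wedge\alpha^{k-1},\qquad
V_{z\overline z}=k(k-1)\int_{Z_z}(\theta\wedge\overline\theta-\zeta\wedge\overline\zeta)\wedge\alpha^{k-2}.
$$
Write $[\theta]=\lambda\alpha+\theta_0$, with $\theta_0$ primitive for the K\"ahler class $\alpha$. By the Hodge--Riemann relations,
$$
\|\theta_0\|^2=-\int\theta_0\wedge\overline\theta_0\wedge\alpha^{k-2},\qquad
\|\zeta\|^2=\int\zeta\wedge\overline\zeta\wedge\alpha^{k-2}
$$
are the squares of norms on cohomology. (If $k=1$, both classes are zero.) Since $V_z=k\lambda V$, we obtain
$$
u_{z\overline z}=\frac{|V_z|^2}{V^2}-\frac{V_{z\overline z}}V
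=k|\lambda|^2+\frac{k(k-1)}V\big(\|\theta_0\|^2+\|\zeta\|^2\big)\geq0 .
$$
Thus $u$ is plurisubharmonic on $B_K$. If $u$ is constant, then $[\theta]=[\zeta]=0$, and $\alpha$ is flat by \eqref{GM}.

By Lemma \ref{limit}, $u$ tends to $-\infty$ at every boundary point of $B_K$ in $B$. So $u$ is upper semicontinuous on $B$. The sub-mean inequality is trivial where $u=-\infty$, and the proof is complete.
\end{proof}

We recall some facts on the space of compact $k$-cycles of a compact manifold $M$ \cite{BM}. The function $\vol(Z)=\int_ZF^k$ is continuous and proper on it, and it has a positive lower bound on nonzero cycles. The reduced smooth cycles form a Zariski open set, over which the universal family is a submersion.

\begin{theorem}\label{compact}
Let $M$ be a compact strong KT manifold and let $\Gamma$ be an irreducible component of its cycle space. If $\Gamma$ contains one connected submanifold admitting a K\"ahler metric, then $\Gamma$ is compact. Every irreducible component of every cycle in $\Gamma$ is in class $\mathcal C$, and is K\"ahler if it is smooth.
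\end{theorem}
\begin{proof}
We may assume that the cycles have dimension $k\geq1$. Let $\tilde\Gamma\to\Gamma$ be a resolution and let $B\subset\tilde\Gamma$ be the preimage of the set of reduced smooth cycles. It is a connected Zariski open set, and $B_K\neq\emptyset$.

By Proposition \ref{psh} and Lemma \ref{class}, $u$ is plurisubharmonic on $B$ and
\begin{equation}\label{bound}
u\leq-\log\vol .
\end{equation}
So $u$ extends to a plurisubharmonic function on $\tilde\Gamma$, which still satisfies \eqref{bound}. Since $\vol$ is proper, the sets $\{u\geq c\}$ are compact. Hence $u$ attains a finite maximum, and it is therefore constant. Now \eqref{bound} says that $\vol$ is bounded, so $\Gamma$ is compact. We also get that $B_K=B$ and that $\alpha$ is flat on $B$.

Let $Z$ be any cycle of $\Gamma$. Choose a holomorphic disc $\Delta\to\tilde\Gamma$ whose centre lies over $Z$ and which maps $\Delta\setminus\{0\}$ into $B$. Let $W\subset M\times\Delta$ be the corresponding family. By embedded resolution, finitely many blow-ups of $M\times\Delta$ along compact submanifolds over $0$ transform $W$ into a manifold $\tilde W$ whose fibre over $0$ is a divisor with simple normal crossings.

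By \cite[Proposition 3.2]{FT} and its proof, $\tilde W$ has a strong KT metric whose fundamental form is the pull-back of $F$ plus a closed $(1,1)$-form $\omega$. For this metric, the class attached to the fibre over $t\neq0$ is $\alpha(t)+[\omega]$. This class is flat, so its top power is constant. By Lemma \ref{limit}, all components of the fibre over $0$ are K\"ahler. Each component of $Z$ is the image of one of them, so it is in class $\mathcal C$. If it is smooth, it is K\"ahler by (c).
\end{proof}

\section{Fibrations and foliations}\label{fibrations}
\begin{theorem}\label{polarized}
Let $f:M\to N$ be a surjective holomorphic map of compact manifolds with connected fibres of positive dimension, and let $N^0$ be its set of regular values. Suppose that $M$ is strong KT and that one fibre over $N^0$ is K\"ahler. Then all fibres over $N^0$ are K\"ahler, and they carry K\"ahler classes forming a flat section of $R^2f_*\R$ on $N^0$.
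\end{theorem}
\begin{proof}
The function $u$ of Proposition \ref{psh} is plurisubharmonic on $N^0$. It is bounded above, by Lemma \ref{class} and the lower bound for $\vol$. So it extends to the compact manifold $N$ and is constant. The claim follows from Proposition \ref{psh}.
\end{proof}

\begin{theorem}\label{subm}
Let $f:M\to N$ be a holomorphic submersion of compact manifolds with connected fibres, one of which is K\"ahler with $b_1=0$. Then $M$ is strong KT if and only if $N$ is strong KT and $M$ carries a closed real $(1,1)$-form which is positive on the fibres. In particular, if $M$ is strong KT and $N$ is K\"ahler, then $M$ is K\"ahler.
\end{theorem}
\begin{proof}
If $\gamma$ is such a form and $F_N$ is a strong KT (respectively K\"ahler) form on $N$, then $\gamma+Cf^*F_N$ is strong KT (respectively K\"ahler) for large $C$.

Conversely, let $M$ be strong KT and let the fibres have dimension $k\geq1$. By Theorem \ref{polarized} they are all K\"ahler and $V$ is constant. Take $F'=F-DS$ as in the proof of Proposition \ref{psh}. We shall modify $S$ so that $\partial F'$ becomes a pull-back from $N$.

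For $v\in T^{1,0}N$, let $\theta_v$ and $\zeta_v$ be the forms defined in that proof. They are exact on the fibre. Hence the holomorphic form $\zeta_v$ vanishes, and $\theta_v=\partial\db h_v$ for a unique function $h_v$ on the fibre with $\int h_vF^k=0$. The function $h_v$ is linear in $v$ and depends smoothly on the base point. So $h=\sum_j h_{\partial/\partial z_j}\,f^*dz_j$ is a well-defined $(1,0)$-form on $M$.

Replace $S$ by $S+h+\overline h$. This does not change $F'$ on the fibres, and it replaces $\partial F'$ by $\partial F'-\partial\db h$. The closed form $\partial F'$ now vanishes whenever two of its arguments are vertical. Contracting it with lifts of two vectors, each of type $(1,0)$ or $(0,1)$, therefore gives a closed $1$-form of pure type on the fibre. Since $b_1=0$, this form is exact. An exact $1$-form of pure type on a compact complex manifold is zero. Thus $\partial F'$ is closed and vanishes on vertical vectors, so
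$$
\partial F'=f^*\xi
$$
for a closed $(2,1)$-form $\xi$ on $N$.

Put $\tau=F'+dS=F+b+\overline b$. Then $d\tau=dF'=f^*(\xi+\overline\xi)$ and $f_*\tau^k=f_*F'^k=V$. Consequently
\begin{equation}\label{push}
d\,f_*\tau^{k+1}=d\,f_*F'^{k+1}=(k+1)V(\xi+\overline\xi).
\end{equation}
Let $F_N$ be the $(1,1)$-part of $f_*\tau^{k+1}$. By \eqref{powers}, $F_N\geq f_*F^{k+1}>0$. The $(2,1)$-part of \eqref{push} shows that $\partial F_N-(k+1)V\xi$ is $\db$-exact. Since $\db\xi=0$, the form $F_N$ is strong KT.

By \eqref{push}, the $(1,1)$-form
$$
\gamma=F'-\frac1{(k+1)V}\,f^*f_*F'^{k+1}
$$
is closed. It represents the K\"ahler class $\alpha(y)$ on each fibre. So each $y\in N$ has a neighbourhood over which $\gamma+dd^c\psi_y$ is positive on the fibres, for some smooth function $\psi_y$. Gluing the $\psi_y$ with a partition of unity on $N$ gives the required form.
\end{proof}

For K\"ahler manifolds the next result is due to Pereira \cite{Pe}, following Edwards, Millett and Sullivan \cite{EMS}.

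\begin{cor}
Let $\mathcal F$ be a nonsingular holomorphic foliation on a compact strong KT manifold $M$. If $\mathcal F$ has a compact K\"ahler leaf with finite holonomy, then all its leaves are compact and K\"ahler, and have finite holonomy.
\end{cor}
\begin{proof}
By Reeb's local stability theorem and \cite{KS}, there is a compact K\"ahler leaf $L$ with trivial holonomy. A neighbourhood of $L$ is fibred by leaves over a ball. By the maximum principle, every cycle close to $L$ is one of these leaves. They therefore form an open subset of an irreducible component $\Gamma$ of the cycle space, and $\Gamma$ is compact by Theorem \ref{compact}.

By analytic continuation, all reduced smooth cycles in $\Gamma$ are leaves. Every other cycle in $\Gamma$ is a limit of these, so its support is a finite union of compact leaves. The union of the cycles of $\Gamma$ is an analytic set with interior points, so it equals $M$. Thus all leaves are compact with bounded volume, and they are K\"ahler by Theorem \ref{compact}. Bounded volume implies finite holonomy \cite{Ep}.
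\end{proof}

\section{Examples}\label{examples}
\subsection{Curves are not removable}
Let $M$ be a non-projective Moishezon threefold, such as Hironaka's example. By (c) it is not strong KT. It has a projective modification which is an isomorphism outside an analytic set $K$ of dimension at most one. Thus $M\setminus K$ is K\"ahler, and the direct image of a K\"ahler form is a strictly positive closed current, smooth outside $K$. So the condition $\Hs(K)=0$ in Theorems \ref{criterion} and \ref{ext} cannot be weakened to $\Hs(K)<\infty$.

\subsection{The Hopf surface}
The form $F=|z|^{-2}dd^c|z|^2$ is strong KT on $\C^2\setminus\{0\}$ and satisfies $\int_{S^3}d^cF\neq0$. By Stokes' theorem, it cannot be modified near $0$ into a pluriclosed form on $\C^2$. So the local extension step, both in Theorem \ref{ext} and in \cite[Proposition 4.4]{FT}, requires $n\geq3$.

The form $F$ descends to $H=(\C^2\setminus\{0\})/\langle2\rangle$. In the strong KT manifold $H\times H$, consider the graphs of the automorphisms $(z_1,z_2)\mapsto(z_1,tz_2)$, for $t\in\C^*$. They lie in one irreducible component of the cycle space. Their volume is at least a constant times
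$$
\int_{1\leq|z|\leq2}\frac{|t|^2}{|z_1|^2+|t|^2|z_2|^2},
$$
which tends to $\infty$ with $|t|$. Hence the K\"ahler hypothesis in Theorem \ref{compact} is necessary.

\subsection{Twistor families}
The twistor space of a K3 surface fibres over $\C\mathbb P^1$ with K\"ahler fibres. No class is K\"ahler for two opposite complex structures, so the conclusion of Theorem \ref{polarized} fails. The strong KT hypothesis in that theorem is therefore necessary. Equivalently, the theorem reproves the fact \cite{Ve} that this twistor space is not strong KT.

\subsection{A strong KT bundle over the Iwasawa manifold}
Following the construction of \cite{KaS}, consider a nilmanifold $M$ with structure equations
$$
d\varphi^1=d\varphi^2=0,\qquad d\varphi^3=\varphi^1\wedge\varphi^2,\qquad
d\varphi^4=\tfrac{1+i}2\,(\varphi^1\wedge\overline\varphi{}^1+\varphi^2\wedge\overline\varphi{}^2).
$$
With $\Omega=\varphi^1\wedge\varphi^2\wedge\overline\varphi{}^1\wedge\overline\varphi{}^2$, we have
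$$
\partial\db(\varphi^3\wedge\overline\varphi{}^3)=-\Omega,\qquad
\partial\db(\varphi^4\wedge\overline\varphi{}^4)=\Omega .
$$
So $i\sum_j\varphi^j\wedge\overline\varphi{}^j$ is strong KT. For a suitable lattice, $M$ is a bundle of elliptic curves over the Iwasawa manifold with its bi-invariant complex structure. On this base $\Omega$ is a nonzero positive $\partial\db$-exact $(2,2)$-form, so the base is not strong KT. Hence the hypothesis $b_1=0$ in Theorem \ref{subm} cannot be omitted.

\end{document}
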